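\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\TT}{\mathcal T}
\newcommand{\SMP}{\mathit{SMP}}
\newcommand{\QSMP}{\mathit{QSMP}}
\newcommand{\TP}{\mathit{TP}}
\newcommand{\Adv}{\mathrm{Adv}}
\DeclareMathOperator*{\E}{\mathbf E}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Tr}{Tr}

\title{\bfseries Quantum Messages versus Shared Randomness\\ in Simultaneous Communication:\\ An Exponential Separation for a Total Function}
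\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Alice and Bob send one message each to a referee, who must evaluate a function of their inputs. Classical players gain a great deal from shared randomness in this model. For the equality function, quantum messages provide a similar gain with nothing shared. Can quantum messages do much \emph{more} than shared randomness when there is no promise on the input?

We show that they can. We give a total Boolean function on $n$-bit inputs that has a simultaneous protocol with $O(\log n)$ qubits and no shared randomness or entanglement, while every classical simultaneous protocol needs $\Omega(n^{1/14})$ bits, even with perfect shared randomness. Exponential gaps between these models were known for relations and for partial functions. For total functions the largest known gap was quadratic.

The proof uses a lifting theorem that may be useful elsewhere: a short message about a vector with bounded independence can be imitated, in its low-degree Fourier coefficients and up to slight noise, by a message about a uniformly random vector.
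\end{abstract}

\section{Introduction}

A basic way to understand a computational resource is to ask what can be substituted for it. In the \emph{simultaneous message passing (SMP)} model the players never hear from each other, so they depend heavily on resources that help them to coordinate. The standard such resource is shared randomness. Bavarian, Gavinsky and Ito~\cite{BGI14} studied the whole range of sources of shared randomness, from independent coins to identical ones. They showed that the worst-case cost of using an imperfect source is governed by how cheaply the players can make their random choices \emph{collide}.

Quantum messages offer another way to coordinate. A player can send all of her choices in superposition and leave it to the referee to match them with those of the other player. This paper compares the two resources on total functions.

\subsection{Resources in SMP communication: definitions and examples}

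Let $f\colon\{0,1\}^n\times\{0,1\}^n\to\{0,1\}$. Alice receives the first argument and Bob the second. Each sends a single message to a referee, who has no input and must output the value of $f$ with probability at least $2/3$. The cost of a protocol is the maximum total length of the two messages.

\begin{definition}
Let $\rho$ be a distribution on pairs. $\SMP_\rho(f)$ is the least cost of a classical protocol in which Alice and Bob hold the two halves of arbitrarily many independent samples from $\rho$. We write $\SMP_{\it priv}$ for independent coins and $\SMP_{\it perf}$ for identical coins. $\QSMP(f)$ is the least cost, in qubits, of a protocol with quantum messages in which the players share \emph{neither randomness nor entanglement}.
\end{definition}

Players with identical coins can imitate any source, so lower bounds on $\SMP_{\it perf}$ apply to every $\SMP_\rho$.

\begin{example}
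The equality function has $\SMP_{\it priv}=\Theta(\sqrt n)$~\cite{NS96,BK97} and $\QSMP=O(\log n)$~\cite{BCWW01}. However, it also has $\SMP_\rho=O(1)$ for every non-product source $\rho$~\cite{BGI14}. Here the weakest correlation does all that quantum messages do.
\end{example}

\begin{example}
Gavinsky~\cite{Gav19} considered \emph{approximate} equality up to a cyclic shift and a translation from a small set. This partial function has $\QSMP=O(\log^2n)$ and $\SMP_{\it perf}=\widetilde\Omega(\sqrt n)$. Its promise excludes pairs at intermediate distance.
\end{example}

\paragraph{Our goal.} We want to know whether a promise is needed for such an advantage.

\begin{question}\label{q:main}
Can shared randomness replace quantum messages for all total functions? That is, is $\SMP_{\it perf}(f)$ bounded by a polynomial in $\QSMP(f)$ and $\log n$ whenever $f$ is total?
\end{question}

To our knowledge, the strongest previous result is a total function with $\QSMP=O(\sqrt n)$ and $\SMP_{\it perf}=\Omega(n)$, found recently by Gavinsky~\cite{Gav26b}.

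\subsection{Our results}

We answer Question~\ref{q:main} in the negative.

\begin{theorem}\label{thm:main}
For infinitely many $n$ there is a total function $\TP_n\colon\{0,1\}^n\times\{0,1\}^n\to\{0,1\}$ such that
\[
\QSMP(\TP_n)=O(\log n)\qquad\text{and}\qquad \SMP_{\it perf}(\TP_n)=\Omega(n^{1/14}).
\]
In particular, $\SMP_\rho(\TP_n)=\Omega(n^{1/14})$ for every source $\rho$.
\end{theorem}

A gap larger than exponential is impossible, since a $k$-qubit message has a sufficiently accurate classical description of length $2^{O(k)}$. Hence the bound $O(\log n)$ is tight. The lower bound holds even if the referee sees the shared randomness.

The name $\TP$ stands for \emph{twisted product}. The formal definition is in Section~\ref{sec:function}.

\begin{definition}[Twisted product, informal]
Alice holds a triple $x$ of low-degree functions on an algebraic curve, and Bob holds another triple $y$. Each also holds a short index. Together the two indices determine a symmetry $\pi$ of the curve and a triple $\tau$. The answer is $1$ if and only if $\pi x+y+\tau$ has the form $(A,B,AB)$.
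\end{definition}

A false identity $C=AB$ fails at many points of the curve, so no promise is needed. To test the identity at a point $P$, the referee needs $y(P)$ and $x(\pi^{-1}P)$. Neither player knows $\pi$, so agreeing on a random point does not produce this collision. A quantum referee can apply $\pi$ to a superposition of all the points.

The lower bound has to exclude arbitrary classical strategies. The main obstacle is that the values of a low-degree function at different points have only bounded independence. We overcome it with the following theorem. A \emph{$c$-bit encoder} on a set is a family of nonnegative functions $(a_m)_{m\in\{0,1\}^c}$ on that set with $\sum_ma_m=1$. We think of $a_m(\omega)$ as the probability of sending $m$ on input $\omega$. For $S,\omega\in\F_2^N$ let $\chi_S(\omega)=(-1)^{S\cdot\omega}$. A random vector is \emph{$K$-wise uniform} if any $K$ of its coordinates are jointly uniform.

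\begin{theorem}[Lifting]\label{thm:lift}
There is an absolute constant $C$ with the following property. Let $1\le c\le w$, $N\ge2$, $0<\eta\le1/2$ and $K\ge Cw^3\eta^{-4}\log^2N$. Let $Z\in\F_2^N$ be $K$-wise uniform, and let $M\in\{0,1\}^c$ be jointly distributed with $Z$. Then there is a $c$-bit encoder $\tilde a$ on $\F_2^N$ such that, for uniform $\omega\in\F_2^N$ and every $m$,
\[
\sum_{|S|\le w}\Bigl(\E[\tilde a_m(\omega)\chi_S(\omega)]-(1-\eta)^{|S|}\,\E[\mathbf 1_{M=m}\,\chi_S(Z)]\Bigr)^2\le2^{-8w}.
\]
\end{theorem}

We have not optimised the exponent $1/14$. The birthday paradox gives $\SMP_{\it priv}(\TP_n)=O(\sqrt n\log n)$, and we do not determine the true complexity between these bounds. Also, $\TP_n$ has a classical one-way protocol of cost $O(\log n)$, so our separation does not extend to stronger classical layouts.

\section{Background and related work}

\paragraph{Quantum simultaneous messages.}
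Quantum fingerprints were introduced in~\cite{BCWW01} and studied further in~\cite{Yao03,GKW06}. An exponential advantage over classical SMP with shared randomness was first shown for a relation~\cite{BJK04} and then for a partial function~\cite{Gav19}. For relations, shared randomness can also be exponentially stronger than quantum messages~\cite{GKRW09}. Imperfect shared randomness in models other than SMP is studied in~\cite{CGMS15}.

\paragraph{Total functions.}
Gavinsky~\cite{Gav26a} obtained an exponential quantum advantage for a total function in the interactive model, and Le Gall~\cite{LeG26} strengthened it. These quantum protocols use at least two messages between the players, in order to locate a certificate and then check it. Anselm, Kundu, Lalonde and Nayak~\cite{AKLN26} gave a total function for which prior entanglement reduces one-way communication exponentially. None of these protocols is available to simultaneous players who share nothing. The classical lower bound in the quadratic separation of~\cite{Gav26b} holds even for one-way protocols, and in this respect that result is stronger than ours.

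\paragraph{Origins of the techniques.}
The closest earlier work is~\cite{Gav19}. From it we take the idea of combining a hidden shift with a small-bias translation, and of bounding the referee's information one coordinate at a time. Section~\ref{sec:cube} is a version of that approach.

Testing a product identity at a random point is the mechanism of fully linear proofs~\cite{BBCGI19}, which are used to remove promises in~\cite{LeG26}. Curves are the standard means of performing such tests over a fixed field~\cite{CC06}. We obtain curves with many symmetries through a class field construction in the style of~\cite{NX01}.

Theorem~\ref{thm:lift} is in the spirit of dense model theorems~\cite{RTTV08}. Transferring $L^2$ approximations to distributions with bounded independence goes back to~\cite{Baz09,Raz09}. What is new here is the combination of product triples with the hidden shift, the lifting theorem, and its use to reduce a total problem to a noisy one.

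\section{Preliminaries}

We write $\log$ for the binary logarithm, and $z_+=\max\{z,0\}$, $z_-=\max\{-z,0\}$. Norms of functions are taken with respect to the uniform distribution unless another one is specified.

\paragraph{Fourier analysis.}
For a function $f$ on an $\F_2$-space and a linear functional $\lambda$, let $\chi_\lambda=(-1)^\lambda$ and $\hat f(\lambda)=\E[f\chi_\lambda]$. For a distribution $\nu$, let $\hat\nu(\lambda)=\E_{e\sim\nu}\chi_\lambda(e)$. Composition of maps is written by juxtaposition.

On $\F_2^N$ we identify functionals with subsets $S\subseteq[N]$. The part of $f$ of degree at most $k$ is $f^{\le k}$. The operator $T_t$ keeps each coordinate with probability $t$ and otherwise resamples it, so it multiplies $\hat f(S)$ by $t^{|S|}$.

\begin{fact}[Hypercontractivity; {\cite[Chapters 9 and 10]{OD14}}]\label{fact:hyp}
(i) Let $\Pi$ be a polynomial of degree at most $j$ in independent bits, each of which takes either value with probability at least $p$. Then $\|\Pi\|_\kappa\le(\kappa/p)^{j/2}\|\Pi\|_2$ for $\kappa\ge2$.
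(ii) On the uniform cube, $\|f^{\le w}\|_2\le3^{w/2}\|f\|_{4/3}$.
\end{fact}

\begin{fact}[Chebyshev's bound; \cite{Riv90}]\label{fact:cheb}
If a real polynomial of degree at most $k$ is bounded by $1$ in absolute value on $[-1,1]$, then its absolute value at $1+x$ is at most $e^{k\sqrt{2x}}$ for every $x\ge0$.
\end{fact}

\subsection{Information theory}

Information is measured in nats. We use the chain rule, the nonnegativity of relative entropy, and Pinsker's inequality. If $X$ has independent coordinates and $U,W$ are disjoint sets of coordinates, then $I(M;X_U\mid X_W)=I(M,X_W;X_U)$. Consequently,
\begin{equation}\label{eq:mono}
I(M;X_U\mid X_W)\ \text{ does not decrease when $W$ is enlarged outside $U$.}
\end{equation}

\subsection{Function fields}

We follow~\cite{Sti09}. Let $F$ be a function field of genus $g$ over $\F_q$ that has a rational place. For a divisor $E$, the space $\LL(E)$ consists of the $z\in F$ with $v_P(z)\ge-v_P(E)$ at all places $P$. By the Riemann--Roch theorem,
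\begin{equation}\label{eq:RR}
\dim\LL(E)=\deg E+1-g\ \text{ if }\deg E\ge2g-1,\qquad \dim\LL(E)\le g\ \text{ otherwise.}
\end{equation}
A nonzero element of $\LL(E)$ has at most $\deg E$ zeros outside the support of $E$. The next lemma is derived from standard results in the appendix.

\begin{lemma}\label{lem:curve}
Let $q=2^{20}$. For infinitely many $d$ there is a function field $F$, with full constant field $\F_q$ and genus $1\le g\le d$, that has:
\begin{enumerate}
\item[(i)] an abelian group $G$ of $\F_q$-automorphisms with $d/\log d\le|G|\le d$, in which the stabiliser of each place $P$ has order at most $\deg P$;
\item[(ii)] a $G$-invariant effective divisor $D$ of degree $d$;
\item[(iii)] a $G$-invariant set $\TT$ of $16d$ rational places outside the support of $D$.
\end{enumerate}
\end{lemma}

We fix these objects for the rest of the paper and assume that $d$ is large.

\section{The function and its quantum protocol}\label{sec:function}

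Define
\[
V=\LL(3D)\oplus\LL(5D)\oplus\LL(8D),\qquad \MM=\{(A,B,AB):A\in\LL(3D),\ B\in\LL(5D)\}\subseteq V .
\]
We regard $V$ as an $\F_2$-space. By~\eqref{eq:RR}, its dimension lies between $260d$ and $320d$. The group $G$ acts linearly on $V$ and preserves $\MM$. For $P\in\TT$ we have $x(P)\in\F_q^3$ and $(\pi x)(P)=x(\pi^{-1}P)$.

We need a way of choosing $\pi$ and $\tau$ that neither player can predict. Let $L$ be the power of two with $d^4\le L<2d^4$.

\begin{lemma}\label{lem:table}
Let $H$ be either $G$ or $V$. There is a table $h\colon[L]^2\to H$ such that, for every nontrivial character $\chi$ of $H$ and all vectors $u_i,v_j$ in a Hilbert space,
\[
\Bigl|\E_{i,j}\chi(h(i,j))\langle u_i,v_j\rangle\Bigr|\le\frac1d\Bigl(\E_i\|u_i\|^2\Bigr)^{1/2}\Bigl(\E_j\|v_j\|^2\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
It suffices that each matrix $(\chi(h(i,j)))_{i,j}$ have operator norm at most $L/d$. Put $h(i,j)=h_0(i+j\bmod L)$ for a uniformly random $h_0$. The singular values of the matrix are the absolute values of the $L$ unnormalised Fourier coefficients of $\chi\circ h_0$. By Hoeffding's inequality, each exceeds $L/d$ with probability at most $4e^{-L/(4d^2)}$. Since $4|H|Le^{-d^2/4}<1$, some $h_0$ works.
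\end{proof}

Fix such tables $\pi\colon[L]^2\to G$ and $\tau\colon[L]^2\to V$.

\begin{definition}[Twisted product]
Alice receives $x\in V$ and $i=(i_1,i_2)\in[L]^2$. Bob receives $y\in V$ and $j=(j_1,j_2)\in[L]^2$. With $\pi=\pi(i_1,j_1)$ and $\tau=\tau(i_2,j_2)$, set
\[
\TP_n\bigl((x,i),(y,j)\bigr)=1\quad\Longleftrightarrow\quad \pi x+y+\tau\in\MM .
\]
\end{definition}

This is a total function on inputs of $n=\log|V|+2\log L=\Theta(d)$ bits. The first half of Theorem~\ref{thm:main} is the easy one.

\begin{proposition}\label{prop:upper}
$\QSMP(\TP_n)=O(\log n)$.
\end{proposition}

\begin{proof}
Let $z=\pi x+y+\tau=(A,B,C)$, let $\MM_0=\{(a,b,ab):a,b\in\F_q\}$, and let $p$ be the fraction of $P\in\TT$ with $z(P)\in\MM_0$. If $z\in\MM$, then $p=1$. Otherwise $C-AB$ is a nonzero element of $\LL(8D)$, so $p\le8d/16d=1/2$.

The players send $i$ and $j$, together with a constant number of copies of $|\phi_x\rangle$ and $|\phi_y\rangle$ respectively, where
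\[
|\phi_x\rangle=|\TT|^{-1/2}\sum_{P\in\TT}|P\rangle|x(P)\rangle .
\]
This takes $O(\log n)$ qubits. The referee now knows $\pi$ and $\tau$, and hence the operator
\[
W=\sum_{P\in\TT}|P\rangle\langle\pi^{-1}P|\otimes\sum_{\substack{u,v\in\F_q^3\\u+v+\tau(P)\in\MM_0}}|v\rangle\langle u| .
\]
We have $\langle\phi_y|W|\phi_x\rangle=p$. Every row and column of $W$ contains $q^2$ ones and otherwise zeros, so $\|W\|\le q^2$. The operator $\mathrm{SWAP}\cdot(W^\dagger\otimes W)$ is Hermitian and has norm at most $q^4$. Its expectation on $|\phi_y\rangle|\phi_x\rangle$ is $p^2$. Measuring it on $O(q^8)=O(1)$ pairs of copies distinguishes $p^2=1$ from $p^2\le1/4$ with probability at least $2/3$.
\end{proof}

The same gap in $p$ gives the classical upper bounds mentioned in the introduction. In the one-way model, Alice sends $i$ and the values of $x$ at $O(1)$ random points. In the SMP model, each player sends the index and the values at $O(\sqrt d)$ random points.

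\section{Products as a source of noise}\label{sec:noise}

Let $\nu$ be the uniform distribution on $\MM$. This section shows that adding a sample of $\nu$ hides every linear functional on $V$ except those that depend on a few local coordinates. It is not enough to take the values at rational places as coordinates. We also need places of higher degree, and further terms of the local expansions.

Fix an integer $1\le c\le d$. For a place $P$ of degree at most $c$ and an integer $s\ge0$, let
\[
\Omega_P^{(s)}=\bigoplus_{r\in\{3,5,8\}}\frac{\{z\in F:v_P(z)\ge-rv_P(D)\}}{\{z\in F:v_P(z)\ge s-rv_P(D)\}} .
\]
This $\F_2$-space has dimension $60s\deg P$ and records $s$ terms of the expansion of a triple at $P$. Put
\[
c_P=\lfloor c/\deg P\rfloor,\qquad \Omega_P=\Omega_P^{(c_P)},\qquad\Omega=\bigoplus_{\deg P\le c}\Omega_P .
\]
We call the $\Omega_P$ \emph{blocks}, and we let $\iota\colon V\to\Omega$ be the natural linear map. Each $\pi\in G$ maps $\Omega_P$ isomorphically to $\Omega_{\pi P}$, and $\iota\pi=\pi\iota$.

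Choose binary coordinates on each block so that, for every $s\le c_P$, the first $60s\deg P$ of them are coordinates on the quotient $\Omega_P^{(s)}$. This identifies $\Omega$ with $\F_2^N$. The group permutes the blocks, but it need not permute the individual coordinates. Set
\[
K=\lfloor d/c\rfloor,\qquad w=60c .
\]

\begin{lemma}\label{lem:coords}
\begin{enumerate}
\item[(i)] The projection of $\iota(V)$ to any $K$ blocks is surjective. In particular, $\iota(x)$ is $K$-wise uniform for uniform $x$, and a nonzero functional $S$ with $S\iota=0$ involves more than $K$ blocks.
\item[(ii)] Every $G$-orbit of blocks has size at least $|G|/c$, and $\log N=O(c+\log d)$.
\item[(iii)] If $|\hat\nu(\lambda)|\ge q^{-c}$, then $\lambda=S\iota$ for some $S$ with $|S|\le w$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $E=\sum c_PP$, summed over the chosen blocks, so that $\deg E\le d$. On $\LL(rD)$ the projection has kernel $\LL(rD-E)$. Since $\deg(rD-E)\ge2d\ge2g$, this kernel has codimension $\deg E$, which is the $\F_q$-dimension of the target.

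(ii) The first statement follows from Lemma~\ref{lem:curve}(i). For the second, take a nonconstant $z\in\LL(3D)$, so that $[F:\F_q(z)]\le3d$. Each place of degree at most $c$ lies over one of the at most $q^{c+1}$ places of $\F_q(z)$ of degree at most $c$. Thus $N\le60c\cdot3d\cdot q^{c+1}$.

(iii) Write $\lambda(A,B,C)=\Tr(\alpha(A)+\beta(B)+\gamma(C))$, where $\alpha,\beta,\gamma$ are $\F_q$-linear and $\Tr$ is the trace to $\F_2$. Let $k$ be the rank of the bilinear form $\gamma(AB)$. Let $K_1\subseteq\LL(3D)$ and $K_2\subseteq\LL(5D)$ be its left and right kernels. Averaging over $B$ gives
\[
\hat\nu(\lambda)=\E_A\Bigl[(-1)^{\Tr\alpha(A)}\,\mathbf 1[\gamma(A\,\cdot)=\beta]\Bigr].
\]
The event in the indicator is empty or a coset of $K_1$. Therefore $|\hat\nu(\lambda)|\ge q^{-c}$ implies that $k\le c$, that $\alpha$ vanishes on $K_1$, and that $\beta$ vanishes on $K_2$.

We have $\dim K_1=3d+1-g-k>g$. Let $E$ be the largest effective divisor with $K_1\subseteq\LL(3D-E)$. By~\eqref{eq:RR}, $\dim\LL(3D-E)=3d-\deg E+1-g$, and so $\deg E\le k$.

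We next show that $\gamma$ vanishes on $\LL(8D-E)$, using the classical base-point-free pencil trick~\cite{ACGH85}. For this purpose we may extend the constants to $\overline{\F}_q$. By the maximality of $E$, the elements of $K_1$ have no common zero as sections of $3D-E$. Choose a nonzero $s_1\in K_1$, and then choose $s_2\in K_1$ that vanishes at none of the finitely many zeros of the section $s_1$. The map
\[
\LL(5D)^2\to\LL(8D-E),\qquad(u,v)\mapsto s_1u+s_2v,
\]
has kernel $\{(s_2z,s_1z):z\in\LL(2D+E)\}$. By~\eqref{eq:RR}, its image has dimension
\[
2(5d+1-g)-(2d+\deg E+1-g)=8d-\deg E+1-g=\dim\LL(8D-E).
\]
So the map is onto. Since $s_1,s_2\in K_1$, the functional $\gamma$ vanishes on its image.

It follows that $\LL(3D-E)\subseteq K_1$ and $\LL(5D-E)\subseteq K_2$. Thus $\lambda$ vanishes on $\bigoplus_r\LL(rD-E)$, which is the kernel of $V\to\bigoplus_P\Omega_P^{(v_P(E))}$. As $\deg E\le c$, we have $v_P(E)\le c_P$ for each $P$ in the support of $E$. Hence $\lambda$ is a combination of at most $60\deg E\le w$ coordinates.
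\end{proof}

\section{Hardness with perfect shared randomness: the lower bound}

We now prove the second half of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:lower}
$\SMP_{\it perf}(\TP_n)=\Omega(n^{1/14})$.
\end{theorem}

\subsection{The proof outline}

We show that a short protocol cannot distinguish an independent pair $(x,y)$ from a pair with $y=\pi x+\tau+e$, where $e\sim\nu$.

Suppose first that the inputs were uniform on the whole cube $\Omega$, and that each player saw a slightly noisy copy of his or her input. The information shared by the two messages is then bounded by a sum of inner products, one for each coordinate. Averaging over $\tau$ leaves only the coordinates that influence both messages. Noise makes the total influence small, and $\pi$ prevents the players from aligning their influential coordinates. This is carried out in Section~\ref{sec:cube}.

The actual inputs lie in the code $\iota(V)$. They cannot be perturbed in a few coordinates, and some of their coordinates determine all the others. The argument for the cube therefore does not apply to them. However, by Lemma~\ref{lem:coords}(iii), the advantage of the protocol depends almost entirely on low-degree Fourier coefficients. Theorem~\ref{thm:lift}, proved in Section~\ref{sec:lift}, reproduces these coefficients on the cube at the price of slight damping.

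Finally, in Section~\ref{sec:finish}, we view the advantage as a low-degree polynomial in the damping parameter. This polynomial is small on an interval that reaches almost up to $1$. Hence it is small at $1$, which corresponds to the original protocol.

\subsection{Hardness over the full cube}\label{sec:cube}

Call an encoder $a$ on $\F_2^N$ \emph{$\eta$-smooth} if there is an encoder $a'$ with $a_m=T_{1-\eta}a'_m$ for all $m$. If $M$ is the message produced by $a$ on a uniform input $X$, define
\[
\Inf_k(a)=I(M;X_k\mid X_{[N]\setminus\{k\}}).
\]

\begin{lemma}\label{lem:inf}
An $\eta$-smooth $c$-bit encoder satisfies $\sum_k\Inf_k(a)\le c/\eta$.
\end{lemma}

\begin{proof}
Let $R_p$ be a random set containing each coordinate independently with probability $p$, and put $t=1-\eta$. Obtain $X'$ from $X$ by resampling the coordinates outside $R_t$, and draw $M$ by applying $a'$ to $X'$. The pair $(X',M)$ is independent of $R_t$.

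Define $\varphi(R)=I(M;X'_R)$ and $\Phi(p)=\E\varphi(R_p)$, so that $0\le\Phi\le c$. By~\eqref{eq:mono}, the derivative
\[
\Phi'(p)=\sum_k\E\bigl[\varphi(R_p\cup\{k\})-\varphi(R_p\setminus\{k\})\bigr]
\]
is nondecreasing in $p$. Since $R_t$ is independent of $X$,
\[
\Inf_k(a)\le I(M;X_k\mid X_{[N]\setminus\{k\}},R_t)=\E\bigl[\varphi(R_t)-\varphi(R_t\setminus\{k\})\bigr].
\]
Summing over $k$ gives $\sum_k\Inf_k(a)\le t\Phi'(t)\le(\Phi(1)-\Phi(t))/(1-t)\le c/\eta$.
\end{proof}

To a $c$-bit encoder $a$, with uniform input $X$ and message $M$, we associate the functions
\[
u_k(m,x_{<k})=\E[(-1)^{X_k}\mid M=m,\ X_{<k}=x_{<k}],\qquad U^a_k(x)=(-1)^{x_k}\sum_ma_m(x)\,u_k(m,x_{<k}).
\]
We put $u_k=0$ when the condition has probability zero. Let $\alpha_k(a)=\E[u_k(M,X_{<k})^2]$. Then
\begin{equation}\label{eq:alpha}
\E U^a_k=\alpha_k(a),\qquad\|U^a_k\|_2^2\le\alpha_k(a),\qquad\alpha_k(a)\le2I(M;X_k\mid X_{<k}).
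\end{equation}
The second relation is Jensen's inequality and the third is Pinsker's. In particular, $\sum_k\alpha_k(a)\le2c$.

\begin{lemma}\label{lem:drift}
Fix $z\in\F_2^N$, let $X$ be uniform, and let $Y=X+z$. Let $M_A$ and $M_B$ be produced by encoders $a$ and $b$ from $X$ and $Y$ respectively, using independent coins. Then
\[
I(M_A;M_B)\le\sum_k\E\bigl[U^a_k(X)\,U^b_k(Y)\bigr].
\]
\end{lemma}

\begin{proof}
Write $\xi_k=(-1)^{x_k}$ and $\zeta_k=(-1)^{y_k}$, where $y=x+z$. Let $v_k$ be the analogue of $u_k$ for $b$. For messages $m,m'$ of positive probability, Bayes' rule gives
\[
\frac{a_m(x)}{\Pr[M_A=m]}=\prod_k(1+\xi_ku_k),\qquad\frac{b_{m'}(y)}{\Pr[M_B=m']}=\prod_k(1+\zeta_kv_k).
\]
Consider
\[
Q(x\mid m,m')=\prod_k\frac{(1+\xi_ku_k)(1+\zeta_kv_k)}{2(1+\xi_k\zeta_ku_kv_k)},
\]
where a factor with zero denominator is replaced by $1/2$. The product $\xi_k\zeta_k=(-1)^{z_k}$ is fixed, and $u_k,v_k$ do not depend on $x_k,\dots,x_N$. So the $k$th factor sums to $1$ over $x_k$, and $Q(\cdot\mid m,m')$ is a probability distribution.

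On the support of $(X,M_A,M_B)$ all the numerators are positive, and hence so are the denominators. There we have
\[
\frac{\Pr[X=x\mid m,m']}{Q(x\mid m,m')}=\frac{\Pr[M_A=m]\Pr[M_B=m']}{\Pr[M_A=m,\,M_B=m']}\prod_k(1+\xi_k\zeta_ku_kv_k).
\]
The expected logarithm of the left side is nonnegative. Therefore
\[
I(M_A;M_B)\le\sum_k\E\ln(1+\xi_k\zeta_ku_kv_k)\le\sum_k\E[(\xi_ku_k)(\zeta_kv_k)].
\]
Averaging over the two messages, which are independent given $X$, completes the proof.
\end{proof}

We return to the space $\Omega=\F_2^N$ of Section~\ref{sec:noise}, with its coordinates ordered block by block. For $u\in[0,1]$, let $\theta\in\Omega$ have independent coordinates, each equal to $1$ with probability $(1-u)/2$. Thus $\E\chi_S(\theta)=u^{|S|}$. In the \emph{cube experiment with parameter $u$}, the variables $i,j\in[L]^2$ and $X\in\Omega$ are uniform, $e\sim\nu$, all of these and $\theta$ are independent, and
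\[
Y=\pi X+\iota(\tau+e)+\theta .
\]
In the \emph{null experiment}, $i,j,X,Y$ are independent and uniform.

\begin{proposition}\label{prop:cube}
Let $a^i$ and $b^j$, for $i,j\in[L]^2$, be $\eta$-smooth $c$-bit encoders on $\Omega$, and let $0\le u\le1-\eta$. Alice applies $a^i$ to $X$ and Bob applies $b^j$ to $Y$. The distributions of the pair of messages in the two experiments are at total variation distance at most $\sqrt{\varepsilon/2}$, where
\[
\varepsilon=\frac{4c^2}{\eta^2}\Bigl(\frac c{|G|}+\frac1d\Bigr)+2c\Bigl(\frac1d+(1-\eta)^K\Bigr).
\]
\end{proposition}

\begin{proof}
Given $i,j,e,\theta$, each of $X$ and $Y$ is uniform. So, by Pinsker's inequality and convexity, it suffices to show that $I(M_A;M_B\mid i,j,e,\theta)\le\varepsilon$ in the cube experiment.

\emph{Averaging over the translation.} Fix $i_1,j_1$, and hence $\pi$. Regard Alice's message as produced from $\pi X$ by the encoder $a^i\pi^{-1}$. Let $U_k^{i_2}$ and $V_k^{j_2}$ be the functions associated with $a^i\pi^{-1}$ and $b^j$. By Lemma~\ref{lem:drift}, the information averaged over $i_2,j_2,e,\theta$ is at most
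\[
\sum_k\sum_Su^{|S|}\,\hat\nu(S\iota)\E_{i_2,j_2}\Bigl[\chi_{S\iota}(\tau(i_2,j_2))\,\widehat{U_k^{i_2}}(S)\,\widehat{V_k^{j_2}}(S)\Bigr].
\]
Put $\bar\alpha_k=\E_{i_2}\alpha_k(a^i\pi^{-1})$ and $\bar\beta_k=\E_{j_2}\alpha_k(b^j)$. By~\eqref{eq:alpha}, the terms with $S=0$ sum to $\sum_k\bar\alpha_k\bar\beta_k$.

If $S\iota\ne0$, we apply Lemma~\ref{lem:table}. If $S\ne0$ but $S\iota=0$, then $|S|>K$ and so $u^{|S|}\le(1-\eta)^K$. By Cauchy--Schwarz, Parseval and~\eqref{eq:alpha}, the terms with $S\ne0$ contribute at most
\[
\Bigl(\frac1d+(1-\eta)^K\Bigr)\sum_k\sqrt{\bar\alpha_k\bar\beta_k}\le2c\Bigl(\frac1d+(1-\eta)^K\Bigr).
\]

\emph{Averaging over the symmetry.} Write $k\in P$ if coordinate $k$ belongs to the block $\Omega_P$, and define
\[
\sigma_{i_1}(P)=2\E_{i_2}\sum_{k\in P}\Inf_k(a^i),\qquad\sigma'_{j_1}(P)=2\E_{j_2}\sum_{k\in P}\Inf_k(b^j).
\]
By Lemma~\ref{lem:inf}, these nonnegative vectors have $\ell_1$-norm at most $2c/\eta$.

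By~\eqref{eq:alpha}, the chain rule and~\eqref{eq:mono}, the sum $\sum_{k\in P}\alpha_k(a^i\pi^{-1})$ is at most twice the information that Alice's message carries about block $P$ of $\pi X$, given all the other blocks. This equals the information it carries about block $\pi^{-1}P$ of $X$, given all the other blocks. By the chain rule and~\eqref{eq:mono} again, the latter is at most $\sum_{k\in\pi^{-1}P}\Inf_k(a^i)$. The same reasoning applies to Bob, with no symmetry. Hence
\[
\sum_k\bar\alpha_k\bar\beta_k\le\sum_P\sigma_{i_1}(\pi^{-1}P)\,\sigma'_{j_1}(P)=\langle\pi\sigma_{i_1},\sigma'_{j_1}\rangle .
\]
Decompose the permutation representation of the abelian group $G$ on the blocks according to the characters of $G$. The trivial character contributes
\[
\sum_O\frac1{|O|}\Bigl(\sum_{P\in O}\sigma_{i_1}(P)\Bigr)\Bigl(\sum_{P\in O}\sigma'_{j_1}(P)\Bigr)\le\frac c{|G|}\cdot\frac{4c^2}{\eta^2},
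\]
where $O$ ranges over the orbits and we used Lemma~\ref{lem:coords}(ii). After averaging over $i_1,j_1$, Lemma~\ref{lem:table} and Cauchy--Schwarz bound the total contribution of the other characters by
\[
\frac1d\max_{i_1}\|\sigma_{i_1}\|_{\ell_2}\max_{j_1}\|\sigma'_{j_1}\|_{\ell_2}\le\frac1d\cdot\frac{4c^2}{\eta^2}.
\]
Adding the three bounds gives $\varepsilon$.
\end{proof}

\subsection{Lifting encoders to the cube}\label{sec:lift}

This subsection proves Theorem~\ref{thm:lift} and is independent of the rest of the construction. It is easy to write down functions on the cube with the desired Fourier coefficients. The difficulty is to show that they are almost nonnegative. By duality, this reduces to the following lemma.

\begin{lemma}\label{lem:pos}
There is an absolute constant $C'$ with the following property. Let $\ell\ge1$, $N\ge2$, $0<\eta\le1/2$ and $k=\lceil20\ell/\eta\rceil$. Let $Z\in\F_2^N$ be $K$-wise uniform, where $K\ge C'\ell^3\eta^{-4}\log^2N$. Then for every $\psi\colon\F_2^N\to[0,1]$, the polynomial $p=(T_{1-\eta}\psi)^{\le k}$ satisfies $\E[p(Z)_-]\le2^{-\ell}$.
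\end{lemma}

We will show that $p(Z)$ is rarely close to any given negative number $-z$, by finding an approximate inverse of $p+z$ that has low degree and moderate norm. The next claim supplies this inverse.

\begin{claim}\label{clm:recip}
Let $\ell$ and $\eta$ be as above, and let $\varphi\colon\F_2^N\to(0,\infty)$ satisfy $\max\varphi\le2^{4\ell}\min\varphi$. Put $H=T_{1-\eta}\varphi$ and $J=1/H$. For all integers $j\ge1$ and $s\ge256\,\ell j^2/\eta^2$,
\[
\|J-J^{\le s}\|_2\le2^{-j}\|J\|_\infty .
\]
\end{claim}

\begin{proof}
Let $\partial_lf(x)=f(x+e_l)-f(x)$. For $U\subseteq[N]$, let $\partial_U=\prod_{l\in U}\partial_l$ and $e_U=\sum_{l\in U}e_l$. Put $B=8\sqrt\ell/\eta$. We first show that, for every $x$ and every $r\ge1$,
\begin{equation}\label{eq:relder}
\sum_{|U|=r}\Bigl(\frac{\partial_UH(x)}{H(x)}\Bigr)^2\le B^{2r}.
\end{equation}
We have $H(x)=\E\varphi(x+\zeta)$, where the $\zeta_l$ are independent bits equal to $1$ with probability $\eta/2$. Define $\vartheta(b)=\Pr[\zeta_l\ne b]/\Pr[\zeta_l=b]-1$. Then $\vartheta(\zeta_l)$ has mean zero and variance at most $2/\eta$. A change of measure gives
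\[
\frac{\partial_UH(x)}{H(x)}=\E\Bigl[f(\zeta)\prod_{l\in U}\vartheta(\zeta_l)\Bigr],\qquad\text{where } f(\zeta)=\frac{\varphi(x+\zeta)}{H(x)} .
\]
In the rest of this paragraph, norms are taken with respect to the law of $\zeta$. For a unit vector $(\gamma_U)_{|U|=r}$, the polynomial $\Pi=\sum_U\gamma_U\prod_{l\in U}\vartheta(\zeta_l)$ has $\|\Pi\|_2\le(2/\eta)^{r/2}$. Let $\kappa=4\ell$, and let $\kappa'$ be the conjugate exponent. Since $\E f=1$ and $0\le f\le2^\kappa$, we have $\|f\|_{\kappa'}\le2$. By H\"older's inequality and Fact~\ref{fact:hyp}(i),
\[
\E[f\Pi]\le2(2\kappa/\eta)^{r/2}(2/\eta)^{r/2}=2(4\sqrt\ell/\eta)^r\le B^r .
\]
Maximising over the unit vector proves~\eqref{eq:relder}.

Next let $\Delta_j=\max_x\bigl(\sum_{|S|=j}(\partial_SJ(x))^2\bigr)^{1/2}$, so that $\Delta_0=\|J\|_\infty$. The discrete product rule, applied to $HJ=1$, gives for $S\neq\emptyset$
\[
\partial_SJ(x)=-\sum_{\emptyset\ne U\subseteq S}\frac{\partial_UH(x)}{H(x)}\;\partial_{S\setminus U}J(x+e_U).
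\]
Consider the part of this sum with $|U|=r$. Apply Cauchy--Schwarz to its $\binom jr$ terms, and then sum over $S$, first over $S\setminus U$ for each fixed $U$. By~\eqref{eq:relder}, this part has $\ell_2$-norm at most $\binom jr^{1/2}B^r\Delta_{j-r}$ as a vector indexed by $S$. Thus
\[
\Delta_j\le\sum_{r=1}^j\binom jr^{1/2}B^r\Delta_{j-r}.
\]
Since $\sum_{r\ge1}2^{-r}/\sqrt{r!}\le1$, induction gives $\Delta_j\le(2B)^j\sqrt{j!}\,\|J\|_\infty$.

Finally, Parseval's identity yields
\[
4^j\sum_S\binom{|S|}j\hat J(S)^2=\sum_{|U|=j}\|\partial_UJ\|_2^2\le\Delta_j^2 .
\]
Using $\binom sj\ge(s/j)^j$, $j!\le j^j$ and $s\ge4B^2j^2$, we conclude that
\[
\|J-J^{\le s}\|_2^2\le(B^2j^2/s)^j\|J\|_\infty^2\le4^{-j}\|J\|_\infty^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pos}]
Put $h=T_{1-\eta}\psi$ and $\delta=2^{-\ell-2}$. Then
\[
\|p\|_2\le1,\qquad\|p-h\|_2\le(1-\eta)^k\le2^{-20\ell},\qquad\|p\|_\infty\le(N+1)^{k/2}\le N^k .
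\]
Let $j=\lceil2k\log N\rceil$ and $s=\lceil256\,\ell j^2/\eta^2\rceil$. For a large enough $C'$ we have $K\ge2(k+s)$. So every polynomial of degree at most $k+s$ has the same second moment under $Z$ as under the uniform distribution.

Fix $z\in[\delta,1/\delta]$, and let $J=1/(h+z)$ and $Q=J^{\le s}$. Then $\|Q\|_2\le\|J\|_\infty\le1/\delta$. Claim~\ref{clm:recip} applies to $\varphi=\psi+z$, because $(1+z)/z\le2/\delta\le2^{4\ell}$. We have
\[
(p+z)Q-1=(p+z)(Q-J)+(p-h)J .
\]
Since $N^k\ge2^{20\ell}\ge1/\delta$, it follows that
\[
\|(p+z)Q-1\|_2\le\frac{2N^k\,2^{-j}+2^{-20\ell}}\delta\le\frac{2^{2-20\ell}}\delta\le\delta^5 .
\]
The bounds on $Q$ and on $(p+z)Q-1$ also hold under $Z$. Whenever $|p+z|\le\delta^5$, either $|Q|\ge\delta^{-5}/2$ or $|(p+z)Q-1|\ge1/2$. By Markov's inequality,
\[
\Pr\bigl[|p(Z)+z|\le\delta^5\bigr]\le4\delta^8+4\delta^{10}\le8\delta^8 .
\]
The interval $[-1/\delta,-\delta]$ is covered by at most $\delta^{-6}$ intervals of this form. Also $\Pr[p(Z)<-1/\delta]\le\delta^2$. Hence $\Pr[p(Z)\le-\delta]\le9\delta^2$, and Cauchy--Schwarz gives $\E[p(Z)_-]\le\delta+3\delta=2^{-\ell}$.
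\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
We apply Lemma~\ref{lem:pos} with $\ell=13w$. Note that $w\le k$ and $2k\le K$. Define
\[
F_m=\sum_{|S|\le k}(1-\eta)^{|S|}\,\E[\mathbf 1_{M=m}\chi_S(Z)]\;\chi_S .
\]
The variables $\chi_S(Z)$ with $|S|\le k$ are orthonormal. Hence $\sum_mF_m=1$ and $\|F_m\|_2\le1$.

Take $\psi=\mathbf 1[F_m<0]$, and let $p$ be as in the lemma. Then
\[
\|(F_m)_-\|_1=-\E[F_m\psi]=-\E[\mathbf 1_{M=m}\,p(Z)]\le2^{-\ell}.
\]
Set $\tilde a_m=(F_m)_+/\sum_{m'}(F_{m'})_+$. The denominator equals $1+\sum_{m'}(F_{m'})_-$, so $\tilde a$ is an encoder, and
\[
\sum_m|\tilde a_m-F_m|\le2\sum_m(F_m)_-
\]
pointwise. Thus $\|\tilde a_m-F_m\|_1\le2^{c+1-\ell}$, while $\|\tilde a_m-F_m\|_2\le2$. By Fact~\ref{fact:hyp}(ii) and the inequality $\|f\|_{4/3}^2\le\|f\|_1\|f\|_2$,
\[
\|(\tilde a_m-F_m)^{\le w}\|_2^2\le3^w\,2^{c+2-13w}\le2^{-8w}.\qedhere
\]
\end{proof}

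\subsection{Removal of the added noise}\label{sec:finish}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $c=\lfloor\kappa d^{1/14}\rfloor$, where $\kappa>0$ is a small constant, and let $d\to\infty$. Use the space $\Omega$ and the parameters $K=\lfloor d/c\rfloor$ and $w=60c$ of Section~\ref{sec:noise}. Put
\[
\eta=\frac1{90w^2},\qquad t=1-\eta .
\]
By Lemma~\ref{lem:coords}(ii), $\log N=O(c)$, and so $w^3\eta^{-4}\log^2N=O(c^{13})$. Thus $K$ satisfies the hypothesis of Theorem~\ref{thm:lift} if $\kappa$ is small enough. In particular, we may assume that $K\ge2w$ and $t^{K/2}\le q^{-c}$.

Suppose that a protocol for $\TP_n$ has cost less than $c$. We encode each message by exactly $c$ bits. Consider two input distributions, in both of which $i,j,x$ are independent and uniform.
\begin{itemize}
\item Under $\mu_1$, we set $y=\pi x+\tau+e$ with an independent $e\sim\nu$. The answer is always $1$.
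\item Under $\mu_0$, the triple $y$ is independent and uniform. The answer is $1$ with probability $|\MM|/|V|=o(1)$.
\end{itemize}
We can therefore fix all the coins so that
\[
\Adv:=\Pr_{\mu_1}[\text{accept}]-\Pr_{\mu_0}[\text{accept}]\ge1/4 .
\]
Let $a^i$ and $b^j$ be the resulting encoders on $V$, and let $R$ be the set of message pairs accepted by the referee. Fourier expansion gives
\[
\Adv=\E_{i,j}\sum_{(m,m')\in R}\ \sum_{\lambda\ne0}\widehat{a^i_m}(\lambda\pi)\,\widehat{b^j_{m'}}(\lambda)\,\chi_\lambda(\tau)\,\hat\nu(\lambda).
\]

\emph{The advantage as a polynomial.} Let $\Lambda=\{\lambda\ne0:|\hat\nu(\lambda)|\ge q^{-c}\}$. This set is $G$-invariant because $\nu$ is. By Lemma~\ref{lem:coords}(iii), each $\lambda\in\Lambda$ equals $S_\lambda\iota$ for some $S_\lambda$ with $|S_\lambda|\le w$. By Lemma~\ref{lem:coords}(i), $S_\lambda$ is the only such functional that involves at most $w$ blocks. In particular, $S_\lambda\pi=S_{\lambda\pi}$. Define
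\[
\Gamma(u)=\E_{i,j}\sum_{(m,m')\in R}\ \sum_{\lambda\in\Lambda}u^{|S_{\lambda\pi}|+2|S_\lambda|}\;\widehat{a^i_m}(\lambda\pi)\,\widehat{b^j_{m'}}(\lambda)\,\chi_\lambda(\tau)\,\hat\nu(\lambda).
\]
This is a real polynomial of degree at most $3w$. There are at most $4^c$ message pairs, and each component of an encoder has $L^2$-norm at most $1$. So, by Cauchy--Schwarz,
\begin{equation}\label{eq:atone}
|\Adv-\Gamma(1)|\le4^cq^{-c}=o(1).
\end{equation}

\emph{Bounding $\Gamma$ on $[0,t^2]$.} Apply Theorem~\ref{thm:lift} to each $a^i$ and each $b^j$, taking $Z$ to be the image under $\iota$ of a uniform element of $V$. We obtain encoders $\tilde a^i$ and $\tilde b^j$ on $\Omega$. For $u\in[0,t^2]$, the encoders
\[
\bar a^i=T_{u/t}\tilde a^i,\qquad\bar b^j=T_{u/t}\tilde b^j
\]
are $\eta$-smooth, since $u/t\le t$. Let $\Adv_u$ be the advantage of $R$, used with these encoders, in distinguishing the cube experiment with parameter $u$ from the null experiment. In Proposition~\ref{prop:cube} we have $\varepsilon=O(c^7\log d/d)=o(1)$. Therefore $|\Adv_u|=o(1)$, uniformly in $u$.

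On the other hand,
\[
\Adv_u=\E_{i,j}\sum_{(m,m')\in R}\ \sum_{S\ne0}\widehat{\bar a^i_m}(S\pi)\,\widehat{\bar b^j_{m'}}(S)\,\chi_{S\iota}(\tau)\,\hat\nu(S\iota)\,u^{|S|}.
\]
Consider a nonzero $S$ that is not one of the $S_\lambda$. Either $|\hat\nu(S\iota)|<q^{-c}$, or $S\iota\in\Lambda\cup\{0\}$. In the second case, Lemma~\ref{lem:coords}(i) gives $|S|>K-w\ge K/2$, so $u^{|S|}\le q^{-c}$. All these terms together contribute at most $4^cq^{-c}$ in absolute value.

For the remaining terms, Theorem~\ref{thm:lift} shows that the vectors
\[
\bigl(\widehat{\bar a^i_m}(S_\lambda)\bigr)_{\lambda\in\Lambda}\qquad\text{and}\qquad\bigl(u^{|S_\lambda|}\,\widehat{a^i_m}(\lambda)\bigr)_{\lambda\in\Lambda}
\]
are at $\ell_2$-distance at most $2^{-4w}$. The same holds for Bob, and all these vectors have norm at most $1$. Replacing the first kind of vector by the second turns the remaining terms into $\Gamma(u)$, and changes their sum by at most $2\cdot4^c2^{-4w}$. We conclude that
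\begin{equation}\label{eq:interval}
\max_{0\le u\le t^2}|\Gamma(u)|=o(1).
\end{equation}

\emph{Extrapolation.} The affine map that takes $[0,t^2]$ to $[-1,1]$ sends $1$ to $2/t^2-1\le1+5\eta$. By Fact~\ref{fact:cheb} and~\eqref{eq:interval},
\[
|\Gamma(1)|\le e^{3w\sqrt{10\eta}}\cdot o(1)=e\cdot o(1).
\]
Together with~\eqref{eq:atone}, this contradicts $\Adv\ge1/4$. Hence every protocol has cost at least $c=\Omega(n^{1/14})$.
\end{proof}

Proposition~\ref{prop:upper} and Theorem~\ref{thm:lower} together give Theorem~\ref{thm:main}.

\appendix

\section{Curves with many symmetries}

We use two published results.

\begin{fact}[Garcia and Stichtenoth~\cite{GS95}]\label{fact:GS}
If the prime power $r$ is a square, then there are function fields with full constant field $\F_r$ and genus tending to infinity, for which the ratio of the number of rational places to the genus tends to $\sqrt r-1$.
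\end{fact}

\begin{fact}[Hilbert class fields; \cite{Ros87,NX01}]\label{fact:hilbert}
Let $F_1$ be a function field with full constant field $\F_q$, and let $\Sigma$ be a nonempty set of its rational places. There is a finite unramified abelian extension $F/F_1$, with full constant field $\F_q$, in which every place of $\Sigma$ splits completely. Its Galois group is isomorphic to the group of divisor classes of degree zero of $F_1$, modulo the classes of the differences $P-P'$ with $P,P'\in\Sigma$.
\end{fact}

\begin{proof}[Proof of Lemma~\ref{lem:curve}]
Apply Fact~\ref{fact:GS} with $r=2^{10}$. We obtain a function field $F_0$ over $\F_r$, of arbitrarily large genus $g_0$, with at least $16g_0+1$ rational places. Let $F_1=F_0\F_q$, where $q=r^2$. It also has genus $g_0$. Let $\Sigma$ consist of the places of $F_1$ above $16g_0+1$ rational places of $F_0$. Let $F$ be given by Fact~\ref{fact:hilbert}, and put
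\[
G=\mathrm{Gal}(F/F_1),\qquad d=g_0|G| .
\]

The differences of places in $\Sigma$ come from divisors of degree zero of $F_0$. They therefore generate a group of order at most the class number $h(F_0)$. By the Hasse--Weil theorem, there are $2g_0$ complex numbers $\omega_l$ of absolute value $32$ such that $h(F_0)=\prod_l(1-\omega_l)$ and $h(F_1)=\prod_l(1-\omega_l^2)$. Thus
\[
|G|\ge\frac{h(F_1)}{h(F_0)}=\prod_l|1+\omega_l|\ge31^{2g_0}.
\]
It follows that $g_0\le\log d$, and so $d/\log d\le|G|\le d$.

The extension is unramified, so the Hurwitz formula gives $g-1=|G|(g_0-1)$. Hence $1\le g\le d$. For the same reason, the order of the stabiliser of a place $P$ is its residue degree over $F_1$, which is at most $\deg P$.

Finally, fix $P_0\in\Sigma$. Let $D$ be $g_0$ times the sum of the $|G|$ places above $P_0$, and let $\TT$ consist of the $16g_0|G|=16d$ places above $\Sigma\setminus\{P_0\}$. All these places are rational, and both $D$ and $\TT$ are $G$-invariant.
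\end{proof}

\end{document}
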